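# Gaussian sketches are universal for unitarily invariant norms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the trade-off between space and approximation for every unitarily invariant matrix norm, both for linear sketches and for one-pass turnstile streams. One sketch, the two-sided Gaussian sketch, is optimal for all these norms at once, up to polylogarithmic factors in space and an absolute constant in the approximation. We also give an explicit formula for the trade-off. For example, a $D$-approximation needs space $\tilde\Theta(1+n^2/D^4)$ for the nuclear norm and $\tilde\Theta(1+n^2/D^{24}+n/D^6)$ for the Schatten 3-norm.

## 1. Introduction

Let $N$ be a norm on $\mathbb R^{n\times n}$ with $N(UAV)=N(A)$ for all orthogonal $U,V$, normalized by $N(e_1e_1^T)=1$. A *$D$-approximation* outputs a number in $[N(A),DN(A)]$ with probability at least $2/3$ on each fixed input. An *algorithm of size $k$* is either of the following.

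* A random linear map $\mathbb R^{n\times n}\to\mathbb R^k$ followed by an arbitrary decoder.
* A one-pass algorithm that receives at most $n^{100}$ updates $A_{ij}\leftarrow A_{ij}\pm1$ and keeps $k$ bits between updates.

Computation is unrestricted. Our streaming lower bounds allow free randomness, while our upper bounds pay for their seeds. The notation $\tilde\Theta$ hides powers of $\log n$.

### Previous work

Błasiok, Braverman, Chestnut, Krauthgamer and Yang [3] ask for a generic near-optimal method for streaming norms, and for universal sketches. They answer both questions for symmetric *vector* norms. For unitarily invariant matrix norms, their results give only the lower bounds inherited from diagonal matrices. The best known results concern particular matrix norms.

* For the operator norm, the sketching dimension is $\Theta(n^2/D^4)$ [2, 11]. For Schatten $p$-norms with even $p$ and fixed accuracy, it is $\Theta(n^{2-4/p})$ [10, 11]. The papers [10, 11] also give lower bounds for Ky Fan norms at fixed accuracy.
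* For non-even $p$ and fixed accuracy, Yang [14] recently proved a lower bound of $n^2/\mathrm{polylog}\,n$ in both models, and a sketch with $o(n^2)$ measurements.
* For the nuclear norm, Li and Woodruff [12] gave a $D$-approximation in space $\tilde O(n^2/D^4)$. Their lower bounds apply only to embeddings $A\mapsto RAS$ decoded by a Schatten norm. For general algorithms and polynomially large $D$, the best lower bound we know of is $\tilde\Omega(\sqrt n/D)$ bits [1].

### Results

Write $\sigma_1(A)\ge\sigma_2(A)\ge\cdots$ for the singular values, padded with zeros. The *effective dimension* of $A$ is
$$d_A(\lambda)=\sum_i\frac{\sigma_i(A)^2}{\sigma_i(A)^2+\lambda},\qquad\lambda>0 .$$
For $1\le t\le n$, call a pair $(A,B)$ of $n\times n$ matrices *$t$-masked* if
$$d_B(1)\ge t,\qquad |d_A(\lambda)-d_B(\lambda)|\le1\ \text{ for all }\lambda\ge1,\qquad \sigma_i(A)\le2\sigma_i(B)+1\ \text{ for all }i.$$
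Let $\Delta_N(t)$ be the supremum of $1$ and the ratios $N(A)/N(B)$ over these pairs. Throughout, $c,C>0$ denote absolute constants, and $n$ exceeds an absolute constant.

**Theorem 1.** Let $1\le t\le n$.

(a) Take $O(\log n)$ independent sketches $GAH^T$, where $G,H$ are Gaussian with $O(t)$ rows. With probability at least $0.9$, they give a $3\Delta_N(t)$-approximation simultaneously for all $N$. In a stream, $O(t^2\log^3n)$ bits suffice.

(b) For every $N$, every algorithm of size $1\le k\le ct^2/\log^{14}n$ has approximation factor at least $c\,\Delta_N(t)$.

Take $t=\min(n,C\sqrt k\log^7n)$ and note that $\Delta_N(n)=1$. This gives the following.

**Corollary 2 (universality).** If some algorithm of size $k$ gives a $D$-approximation to $N$, then the Gaussian sketch gives a $CD$-approximation with $O(k\log^{15}n)$ measurements, or $O(k\log^{17}n)$ bits.

For an explicit formula, let $\varphi(m)=N(I_m\oplus0)$. Let $\beta>0$ be the least number for which the values $y_i=\min\{1,\beta^2/\varphi(i)^2\}$ satisfy $\sum_{i\le n}y_i=t$. Put
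$$S_l=1+\sum_{i\le n}y_i^l,\qquad \Psi_N(t)=\max_{1\le m\le n}\ \inf_{l=1,2,\dots}\ \frac{\varphi(m)}{\beta}\Big(\frac{S_l}{m}\Big)^{1/(2l)}.$$

**Theorem 3.** We have $\Delta_N(t)\le C\,\Psi_N(t)\log^{5/2}n$. Every algorithm of size $1\le k\le ct^2/\log^{14}n$ has approximation factor at least $c\,\Psi_N(t)/\log^{5/2}n$.

**Corollary 4.** In both models, the least size of a $D$-approximation is as follows. In (i) and (ii), $p$ is fixed and $D\ge1$ is arbitrary.

(i) For the Schatten $p$-norm with $1\le p<2$, it is $\tilde\Theta\big(1+n^2/D^{4p/(2-p)}\big)$.

(ii) For the Schatten $p$-norm with $p/2=j+\theta$, where $j\ge1$ is an integer and $0<\theta<1$, it is
$$\tilde\Theta\Big(1+\frac{n^2}{D^{2p/(\theta(1-\theta))}}+\frac{n^{2-2/(j+1)}}{D^{2p/(\theta(j+1))}}+\frac{n^{2-4/p}}{D^4}\Big).$$

(iii) For the Ky Fan $\sqrt n$-norm, with $n$ a square and $D=n^\delta$, it is $\tilde\Theta\big(n^{2-8l\delta/(2l-1)}\big)$. Here $l\ge2$ is an integer and $\frac1{4l}<\delta<\frac1{4l-4}$ is fixed.

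Part (i) shows that the algorithm of [12] is optimal for every $D$, up to logarithms. In (iii) the exponent is discontinuous in $\delta$. The Frobenius norm gives $D=O(n^{1/4})$ in logarithmic space, yet every fixed $\delta<1/4$ needs more than $n^{2/3}$ space.

Because of the constant in Corollary 2, we do not characterize $(1+\varepsilon)$-approximation for general $N$. We have not optimized the logarithms.

### Ideas and credit

We build on two ideas of [12]. The first is to analyze a Gaussian sketch by splitting the spectrum into a head and a well-spread tail. We show that the same sketch also recovers $d_A$ to within an additive constant, wherever $d_A\le t$. This is a finite-sample form of the Marchenko–Pastur relation between sketching and ridge regularization; see [9].

The second idea is that a sketch confuses a Gaussian matrix with a low-rank product of Gaussians. We prove a version of this for arbitrary measurements and decoders. Moment matching, as in [10, 14], needs Gaussian noise when the measurements are arbitrary. That noise has full rank and can swamp the norm. We generate it instead from low-rank matrices, starting with negligible noise and doubling its variance $O(\log n)$ times (Proposition 11).

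Lemma 8 combines the Hermite method for moment matching (see [4]) with the truncated $\chi^2$ calculation of [11]. General transfers from sketches to streams appear in [5, 8]. We give a short direct proof of the case we need, using the random-prefix construction of [6, 8].

## 2. Preliminaries

Let $K=\lceil10\log_2n\rceil$. We write $\|\cdot\|$ for the operator norm of a matrix and for the total variation norm of a signed measure.

The norm $N$ is monotone in the singular values. It satisfies $N(PAQ)\le\|P\|N(A)\|Q\|$ and $\|A\|\le N(A)\le\sum_i\sigma_i(A)$. Splitting the indices into dyadic blocks gives
$$\max_m\sigma_m(A)\varphi(m)\le N(A)\le K\max_m\sigma_m(A)\varphi(m).\tag{1}$$

We use the following classical facts. Here $G$ is an $a\times b$ standard Gaussian matrix.

* If $a\ge b$, the $b$ singular values of $G$ lie in $\sqrt a\pm(\sqrt b+u)$ with probability at least $1-2e^{-u^2/2}$.
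* (Chevet–Gordon) $\mathbb E\|GM\|\le\sqrt a\|M\|+\|M\|_F$.
* (Poincaré) $\operatorname{Var}f(G)\le\mathbb E|\nabla f(G)|^2$.
* (Anderson) Translating a centered Gaussian vector cannot increase the probability that it lies in a given symmetric convex set.
* (Markov) A polynomial $f$ of degree at most $K$ has $\sup_{[0,b]}|f'|\le(2K^2/b)\sup_{[0,b]}|f|$.

For a signed measure, write $\mu[j]=\int x^j\,d\mu$. Apply Markov's polynomial inequality, Hahn–Banach and the Riesz representation theorem to $f\mapsto f^{(l)}(0)/l!$. For $1\le l\le K$ and $b>0$, this gives a signed measure $\omega_{l,b}$ on $[0,b]$ with
$$\omega_{l,b}[j]=\mathbf 1_{j=l}\quad(0\le j\le K),\qquad\|\omega_{l,b}\|\le(2K^2/b)^l.\tag{2}$$

## 3. The universal sketch

Put $s=t+2$ and $T=\lceil C_0s\rceil$, where $C_0$ is a large constant. Let $G,H$ be independent $T\times n$ matrices with independent $\mathcal N(0,1/T)$ entries, and let $Y=GAH^T$. Write $e_A=\min(d_A,s)$. Since $|\lambda d_A'(\lambda)|\le d_A(\lambda)$, the function $e_A$ is $s$-Lipschitz in $\ln\lambda$.

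**Lemma 5.** With probability at least $0.99$, for all $i$ and all $\lambda$ with $d_A(\lambda)\le s$,
$$|\sigma_i(Y)-\sigma_i(A)|\le0.1\big(\sigma_i(A)+\sqrt\lambda\big).$$

*Proof.* Let $\lambda_*$ be the infimum of these $\lambda$, and let $\epsilon=10^{-4}$. Split the singular value decomposition as $A=A_1+A_2$, where $A_1$ has the singular values above $\epsilon\sqrt{\lambda_*}$. Then
$$\operatorname{rank}A_1\le2s/\epsilon^2,\qquad\|A_2\|\le\epsilon\sqrt{\lambda_*},\qquad\|A_2\|_F^2\le2s\lambda_* .$$
With probability at least $0.995$, $G$ and $H$ preserve lengths within $1\pm\epsilon$ on the column and row spaces of $A_1$. In that case $\sigma_i(GA_1H^T)=(1\pm3\epsilon)\sigma_i(A_1)$ for all $i$.

Two applications of Chevet–Gordon give
$$\mathbb E\|GA_2H^T\|\le\|A_2\|+2\|A_2\|_F/\sqrt T\le2\epsilon\sqrt{\lambda_*}.$$
So $\|GA_2H^T\|\le0.04\sqrt{\lambda_*}$ with probability at least $0.995$. Weyl's inequality finishes the proof. ∎

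**Lemma 6.** Let $A$ be any matrix with $n$ rows, let $\lambda>0$, and let $u=e_A(\lambda)$. Then
$$\mathbb E\,\big|e_{GA}\big(\lambda(1-u/T)\big)-u\big|\le C\sqrt{s/T},$$
where $C$ does not depend on $C_0$.

*Proof.* If $d_A(\lambda)>s$, increasing $\lambda$ until $d_A(\lambda)=s$ can only increase the left side. So assume $u=d_A(\lambda)\le s$. Rescale so that $\lambda(1-u/T)=1$. Then $\lambda\le2$ and $d_A(1)\le2s$.

Let $x_i=\sigma_i(A)^2$. By rotation invariance we may write $GAA^TG^T=\sum_ix_ig_ig_i^T$ with independent $g_i\sim\mathcal N(0,I_T/T)$. Put
$$Q=\Big(I+\sum_ix_ig_ig_i^T\Big)^{-1},\qquad X=d_{GA}(1)=T-\operatorname{tr}Q .$$
Define $Q_i,X_i$ by omitting the $i$-th summand. Let $q_i=g_i^TQ_ig_i$ and $f_i(q)=x_iq/(1+x_iq)$. The Sherman–Morrison formula gives
$$Qg_i=\frac{Q_ig_i}{1+x_iq_i},\qquad X=\sum_if_i(q_i),\qquad0\le X-X_i\le1 .$$
Since $f_i$ is increasing and concave and $\mathbb Eq_i\le1$, we have $\mathbb EX\le d_A(1)\le2s$.

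*Variance.* As $0\preceq Q,Q_i\preceq I$,
$$|\nabla_{g_i}X|^2=4x_i^2|Q^2g_i|^2\le\frac{4x_i^2q_i}{(1+x_iq_i)^2}\le4\min(x_i,1/q_i).$$
If $X\le T/4$ then $X_i\le T/4$. On the latter event, $Q_i$ has at least $T/2$ eigenvalues that are at least $1/2$, so
$$\mathbb E[1/q_i\mid Q_i]\le2T/(T/2-2)\le8.$$
The Poincaré inequality therefore gives
$$\operatorname{Var}\min(X,T/4)\le\frac4T\sum_i\min(x_i,8)\le Cs/T .$$
By Chebyshev's inequality, $\Pr(X>T/4)\le Cs/T^3$. Since $0\le X\le T$, it follows that $\operatorname{Var}X\le Cs/T$.

*Mean.* Let $\bar q=1-\mathbb EX/T\in[1/2,1]$. Given $Q_i$, the variable $q_i$ has mean $1-X_i/T$ and variance at most $2/T$. Hence $|\mathbb Eq_i-\bar q|\le1/T$ and $\mathbb E(q_i-\bar q)^2\le C/T$. The identity
$$f_i(q)-f_i(\bar q)=\frac{x_i(q-\bar q)}{(1+x_i\bar q)^2}-\frac{x_i^2(q-\bar q)^2}{(1+x_i\bar q)^2(1+x_iq)}$$
now gives $|\mathbb Ef_i(q_i)-f_i(\bar q)|\le Cf_i(\bar q)/T$. Summing over $i$ yields $|\mathbb EX-d_A(1/\bar q)|\le Cs/T$.

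The function $v\mapsto v-d_A(1/(1-v/T))$ has derivative at least $1$ and vanishes at $u$. Thus $|\mathbb EX-u|\le Cs/T$, and so $\mathbb E|X-u|\le C\sqrt{s/T}$. Truncating $X$ at $s\ge u$ only reduces the error. ∎

**Lemma 7.** From $O(\log n)$ independent copies of $Y$, one can compute a function $\hat e$ such that $\sup_{\lambda>0}|\hat e(\lambda)-e_A(\lambda)|\le0.1$ with probability $1-o(1)$.

*Proof.* The map $F_\lambda(v)=e_Y(\lambda(1-v/T)^2)$ sends $[0,s]$ to itself and has Lipschitz constant at most $4s/T\le1/2$. Its fixed point $v_Y(\lambda)$ is nonincreasing in $\lambda$ and lies in $[0,\min(s,\operatorname{rank}A)]$.

Let $u=e_A(\lambda)$, $\lambda'=\lambda(1-u/T)$ and $u'=e_{GA}(\lambda')$. Apply Lemma 6 to $A$, and then conditionally on $G$ to $(GA)^T$. Both $\mathbb E|u'-u|$ and $\mathbb E|e_Y(\lambda'(1-u'/T))-u'|$ are $O(\sqrt{s/T})$. By the Lipschitz property, so is $\mathbb E|F_\lambda(u)-u|$.

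Since $|v_Y(\lambda)-u|\le2|F_\lambda(u)-u|$, for large $C_0$ we have $|v_Y(\lambda)-u|\le1/20$ with probability at least $0.9$.

Let $\hat e$ be the pointwise median of the copies of $v_Y$. Consider the $O(s)$ points at which $e_A$ equals a multiple of $1/20$ strictly between $0$ and $\min(s,\operatorname{rank}A)$. With probability $1-o(1)$, $\hat e$ is within $1/20$ of $e_A$ at all of them. Monotonicity gives the claim for every $\lambda$. ∎

**Proof of Theorem 1(a).** Let $Y$ be the first copy. Call $B\in\mathbb R^{n\times n}$ *consistent* if the following hold for every $\lambda>0$:

* $|e_B(\lambda)-\hat e(\lambda)|\le1/2$;
* if $d_B(\lambda)\le s$, then $|\sigma_i(Y)-\sigma_i(B)|\le0.2(\sigma_i(B)+\sqrt\lambda)$ for all $i$.

Output the supremum of $N(B)$ over consistent $B$. On the events of Lemmas 5 and 7, $A$ is consistent, so the output is at least $N(A)$.

Let $B$ be consistent and suppose $d_A(\lambda)\le t$. Then $e_B(\lambda)\le t+1<s$, and therefore
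$$|d_B(\lambda)-d_A(\lambda)|\le1,\qquad\sigma_i(B)\le2\sigma_i(A)+\sqrt\lambda.\tag{3}$$
If $d_A(\tau)=t$ for some $\tau>0$, then $(B/\sqrt\tau,A/\sqrt\tau)$ is $t$-masked, so $N(B)\le\Delta_N(t)N(A)$. Otherwise (3) holds for all $\lambda>0$, so $N(B)\le2N(A)$.

*Finite precision.* In a stream, $A$ has integer entries bounded by $n^{100}$. Generate each Gaussian approximately from $O(\log n)$ bits. With probability $1-o(1)$, each sketch then moves by at most $n^{-10}$ in operator norm. Hence $\hat e$ moves by $o(1)$ on $\lambda\ge n^{-2}$.

Require consistency only on that range, so that $A$ remains consistent. If $d_A(n^{-2})\ge t$, argue as before. Otherwise (3) gives $N(B)\le2N(A)+1$, which is at most $3N(A)$ when $A\neq0$. Output $0$ if the rounded $Y$ is zero. For $A\ne0$ this has probability $o(1)$, since the unrounded entry $Y_{11}$ exceeds $n^{-3}$ in absolute value with probability $1-o(1)$.

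*Randomness.* We follow [7]. For $S\ge\log n$, Nisan's generator [13] produces $n$ blocks of $S$ bits from a seed of $O(S\log n)$ bits. It changes the final-state distribution of any read-once branching program of width $2^S$ by $o(1)$.

For fixed $A$ and fixed right factors $H$, such a program computes all the sketches by reading the columns of the left factors in order, with $S=O(t^2\log^2n)$. So we may derandomize the left factors. By symmetry, we may then derandomize the right factors with an independent seed. The decoder uses only the sketches. ∎

## 4. Hiding a spectrum from linear measurements

For random $n\times n$ matrices, let
$$\operatorname{dist}_k(M,M')=\sup_Ld_{TV}(LM,LM'),$$
where $L$ ranges over linear maps to $\mathbb R^k$ and $k\le n^2$. We may assume that $L$ has orthonormal rows. This distance satisfies the triangle inequality. It does not increase when the same independent random matrix is added to both arguments.

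For a finite measure $\mu$ with bounded support in $[0,\infty)$, define
$$M(\mu)=\sum_x\sqrt x\,g_xh_x^T .$$
Here $x$ runs, with multiplicity, over a Poisson process of intensity $\mu$, and the $g_x,h_x$ are independent standard Gaussian vectors in $\mathbb R^n$. Let $\Gamma$ be an $n\times n$ standard Gaussian matrix. Random matrices in a sum are taken to be independent, so $M(\mu+\nu)$ has the law of $M(\mu)+M(\nu)$. Put $\rho=10K\sqrt k$.

**Lemma 8.** Fix $L$, and let $P_x$ be the law of $L(\Gamma+\sqrt x\,gh^T)$. There are signed measures $Q_1,\dots,Q_K$ with $\|Q_j\|\le\rho^j$ such that, for all $x\ge0$,
$$\Big\|P_x-P_0-\sum_{j=1}^Kx^jQ_j\Big\|\le(\rho x)^{K+1}.$$

*Proof.* Let $Z=L(gh^T)$. It is symmetric with identity covariance. For fixed $z$, we have $\langle z,Z\rangle=g^TBh$ for a matrix $B$ with $\|B\|_F=|z|$. Integrating over $g$ and then using convexity gives
$$\mathbb E\langle z,Z\rangle^{2j}\le((2j-1)!!)^2|z|^{2j}\le(2j)!\,|z|^{2j},\qquad\mathbb E|Z|^{2j}\le(2j)!\,k^j.\tag{4}$$

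Relative to $P_0=\mathcal N(0,I_k)$, the density of $\mathcal N(\sqrt xz,I_k)$ has the Hermite expansion $\sum_{l\ge0}x^{l/2}h_{l,z}$. Its terms satisfy
$$h_{l,-z}=(-1)^lh_{l,z},\qquad\langle h_{l,z},h_{l',z'}\rangle_{L^2(P_0)}=\mathbf 1_{l=l'}\,\langle z,z'\rangle^l/l!\,.$$
For an event $E$ determined by $|Z|$, the averages $\mathbb E[\mathbf 1_Eh_{l,Z}]$ vanish for odd $l$. Put $f_{j,E}=\mathbb E[\mathbf 1_Eh_{2j,Z}]$. Expanding the square with an independent copy of $Z$ and using (4) gives
$$\|f_{j,E}\|_2^2\le\mathbb E\big[\mathbf 1_E|Z|^{2j}\big].$$
Let $Q_j$ have density $f_{j,E}$ with $E$ the sure event. Then $\|Q_j\|\le(2j\sqrt k)^j\le\rho^j$.

Now let $U=2x|Z|$. The remainder in the statement is the sum of two measures. The first is the part of $P_x$ coming from $\{U>1\}$, which has mass at most $\mathbb EU^{K+1}$. The second has density
$$-\sum_{0\le j\le K}x^jf_{j,\{U>1\}}+\sum_{j>K}x^jf_{j,\{U\le1\}} .$$
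These terms are orthogonal, and the $j$-th has squared norm at most $4^{-j}\mathbb EU^{2K+2}$. So the remainder has norm at most $3(\mathbb EU^{2K+2})^{1/2}$. By (4), this is at most $(\rho x)^{K+1}$. ∎

**Lemma 9.** For $v>0$ and $a\ge0$,
$$\operatorname{dist}_k\big(M(\mu)+\sqrt v\,\Gamma,\ M(\nu)+\sqrt{v+a}\,\Gamma\big)\le\sum_{j=1}^K\Big(\frac\rho v\Big)^j\big|\mu[j]-\nu[j]-a\mathbf 1_{j=1}\big|+\Big(\frac\rho v\Big)^{K+1}(\mu+\nu)[K+1].$$

*Proof.* Rescale to $v=1$, fix $L$, and first take $a=0$. Let $\pi_x$ be the law of $\sqrt xZ$. The law of $LM(\mu)$ is the convolution exponential of $\int(\pi_x-\delta_0)\,d\mu(x)$.

Let $\mu_u=(1-u)\nu+u\mu$. The derivative in $u$ of the law of $L(M(\mu_u)+\Gamma)$ is the law of $LM(\mu_u)$ convolved with $\int(P_x-P_0)\,d(\mu-\nu)(x)$. Lemma 8 bounds the norm of this derivative by the right side of the statement. Integrate over $u\in[0,1]$.

For $a>0$, apply this bound to $\nu+(a/\epsilon)\delta_\epsilon$ and let $\epsilon\to0$. The added measure has first moment $a$, and its higher moments tend to zero. By the central limit theorem, $LM((a/\epsilon)\delta_\epsilon)$ converges weakly to $\mathcal N(0,aI_k)$. Total variation is lower semicontinuous under weak convergence. ∎

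**Lemma 10.**

(a) Suppose $\mu=\sum_{i\le n}\mu_i$, where $\mu_i$ has mass at most $1$ and is supported on $[0,\sigma_i(B)^2]$. Then $\mathbb EN(M(\mu))\le CnN(B)$. In particular, if $\mu$ is supported on $[0,b]$ and has mass at most an integer $m\le n$, then $\mathbb EN(M(\mu))\le Cn\sqrt b\,\varphi(m)$.

(b) Suppose $\mu\ge10\sum_{i:\sigma_i(A)>0}\delta_{\sigma_i(A)^2}$, and let $W$ be any independent random matrix. Then $N(M(\mu)+W)\ge cnN(A)$ with probability at least $0.99$.

*Proof.* (a) Let $\kappa_i$ count the points coming from $\mu_i$, and let $R=\lceil\max_m(\kappa_1+\dots+\kappa_m)/m\rceil$. Since $\Pr(\kappa_1+\dots+\kappa_m\ge um)\le e^{-(u-2)m}$, a union bound gives $\mathbb ER\le C$.

List the points in order of $i$ and deal them cyclically into $R$ groups. The $j$-th point of a group comes from an index $i\ge j$, so it is at most $\sigma_j(B)^2$. Each group therefore contributes a matrix $G\Sigma H^T$ with $N(\Sigma)\le N(B)$, where $G,H$ are standard Gaussian with at most $n$ columns. Its expected norm is at most $4nN(B)$.

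(b) Realize the process as a union of independent processes, one for each term $10\delta_{\sigma_i(A)^2}$ and one for the remainder. Let $A'$ be the part of the singular value decomposition of $A$ whose indices receive a point. Then $\mathbb EA'=(1-e^{-10})A$, so $\mathbb EN(A')\ge(1-e^{-10})N(A)$. Since also $N(A')\le N(A)$, we have $N(A')\ge N(A)/2$ with probability at least $1-2e^{-10}$.

The largest $\lfloor n/16\rfloor$ singular values of $A'$ carry at least $1/32$ of its norm. Take one point for each of them that is nonzero. These points contribute a matrix $G\Sigma H^T$. With probability $1-o(1)$, both $G$ and $H$ have least singular value at least $\sqrt n/2$. On these events $N(G\Sigma H^T)\ge nN(A)/256$.

Conditionally on everything except $G$, this matrix is a centered Gaussian. By Anderson's inequality, adding the other summands cannot increase the probability that the norm is small. ∎

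The next proposition is the main step. It obtains the effect of full-rank noise at the cost, in norm, of low-rank matrices.

**Proposition 11.** For every $C_1\geq 1$ there is $C_2$ with the following property. Let $\Lambda=C_1K^3$ and $t\ge C_2K^7\sqrt k$. Suppose $y_1,\dots,y_n\in[0,1]$ satisfy $\sum_iy_i\ge t$ and $\sqrt{y_i}\,\varphi(i)\le\gamma$ for all $i$. Suppose also that
$$|\mu[j]-\nu[j]|\le\Lambda^j\quad(1\le j\le K),\qquad(\mu+\nu)[K+1]\le n^2\Lambda^{K+1}.\tag{5}$$
Then there is a random matrix $W$ with
$$\mathbb EN(W)\le Cn\gamma,\qquad\operatorname{dist}_k\big(M(\mu)+W,\ M(\nu)+W\big)\le0.01 .$$

*Proof.* Since $\sum_{i\le n}1/i\le K$, some $m$ has $my_m\ge t/K$. Put $b=y_m$ and $v=mb/(2K^2)$. For large $C_2$,
$$m\ge t/K\ge4K^2\rho,\qquad v\ge t/(2K^3)\ge1000\rho\Lambda .$$
For $0\le i\le K$, let $b_i=2^{-i}b$ and $v_i=2^{-i}v$. Let $\alpha_i$ and $\alpha_i'$ be the positive and negative parts of $v_i\omega_{1,b_i}$. By (2), their total mass is at most $m$. Their first moments differ by $v_i$, and their moments of orders $2,\dots,K$ agree. Since $v_{i-1}=2v_i$, Lemma 9 gives, for $i\ge1$,
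$$\operatorname{dist}_k\big(M(\alpha_i)+\sqrt{v_i}\,\Gamma,\ M(\alpha_i')+\sqrt{v_{i-1}}\,\Gamma\big)\le m\Big(\frac{\rho b_i}{v_i}\Big)^{K+1}\le n2^{-K}.\tag{6}$$
Define
$$W=\sqrt{v_K}\,\Gamma+\sum_{i=1}^KM(\alpha_i),\qquad W'=\sum_{i=1}^KM(\alpha_i').$$
Applying (6) for $i=K,K-1,\dots,1$ shows that
$$\operatorname{dist}_k(W,\ W'+\sqrt v\,\Gamma)\le Kn2^{-K}=o(1).$$
By Lemma 9 and (5),
$$\operatorname{dist}_k\big(M(\mu)+\sqrt v\,\Gamma,\ M(\nu)+\sqrt v\,\Gamma\big)\le1/999+o(1).$$
Add $W'$ to both arguments and use the triangle inequality. This proves the distance bound.

Finally, $v_K\le bn^{-9}$ and $\mathbb EN(\Gamma)\le2n^{3/2}$. So Lemma 10(a) gives
$$\mathbb EN(W)\le Cn\sqrt b\,\varphi(m)\sum_{i\ge0}2^{-i/2}\le Cn\gamma.\qquad∎$$

## 5. Hard pairs defeat sketches and streams

Call random matrices $(M_0,M_1)$ *$(k,D)$-hard* if $\operatorname{dist}_k(M_0,M_1)\le0.01$ and, for some $a>0$,
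$$\mathbb EN(M_0)\le a,\qquad\mathbb EN(M_1)\le n^2a,\qquad\Pr(N(M_1)\ge Da)\ge0.99 .$$

**Lemma 12.** If a $(k,D)$-hard pair exists with $k\ge1$, then every algorithm of size $k$ has approximation factor at least $D/200$.

*Proof.* Scale to $a=1$, and suppose an algorithm has factor $1\le D'<D/200$. We have $N(M_0)\le100$ with probability at least $0.99$, and $101D'<D-1$. Thresholding the output therefore distinguishes $M_0$ from $M_1$, with acceptance probabilities differing by at least $0.31$. This remains true if the input is perturbed by at most $1$ in the norm $N$. For a linear sketch, it contradicts $\operatorname{dist}_k\le0.01$.

For a streaming algorithm, set $J=n^{56}$, $\epsilon=n^{-23}$, $\eta=n^{-3}$ and $\delta=n^{-59}$. Let $X_1,\dots,X_J$ be independent standard Gaussian matrices. For $b\in\{0,1\}$, form the $J+1$ blocks
$$\epsilon X_1,\ \dots,\ \epsilon X_J,\qquad F_b=M_b+\eta\Gamma-\epsilon\sum_iX_i .$$
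Divide each block by $\delta$, round its entries to integers, and feed it to the algorithm as unit updates.

The expected stream length is $O(n^{94})$. With probability $1-o(1)$, the length is at most $n^{100}$, and $\delta$ times the final matrix is within $1$ of $M_b$ in the norm $N$. So the algorithm distinguishes the two cases with advantage at least $0.3$. Use a separate string of fresh coins for each block, and fix all coins so as to keep this advantage.

Let $\Pi$ be the sequence of memory states after the first $J$ blocks. Its law does not depend on $b$, and the output is a function of $(\Pi,F_b)$. We show that the laws of $(\Pi,F_0)$ and $(\Pi,F_1)$ are within $0.01+o(1)$, a contradiction.

*Few directions have small variance.* Each event $\{\Pi=\pi\}$ is a product event $\{X_i\in E_i\text{ for all }i\}$. So the $X_i$ remain independent given $\Pi=\pi$. Let $\Sigma_i$ be their conditional covariances on $\mathbb R^{n^2}$, and let $\Sigma=J^{-1}\sum_i\Sigma_i$.

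The conditional law of $X_i$ has relative entropy $-\ln\Pr(X_i\in E_i)$ with respect to the standard Gaussian. Gaussians maximize entropy at given covariance, so this is at least $\frac12\operatorname{tr}(\Sigma_i-I-\ln\Sigma_i)$. By convexity,
$$\tfrac12\operatorname{tr}(\Sigma-I-\ln\Sigma)\le-J^{-1}\ln\Pr(\Pi=\pi).$$
There are at most $2^{kJ}$ sequences $\pi$. So the right side is at most $(k+1)\ln2$, except with probability $2^{-J}$.

Every eigenvalue of $\Sigma$ contributes a nonnegative amount to the left side. An eigenvalue below $n^{-2}$ contributes at least $\ln n-\frac12$. Hence the eigenvectors of these small eigenvalues span a space $V$ of dimension at most $k$.

*Gaussian replacement.* Given $\Pi$, replace the $X_i$ in $F_b$, one at a time, by independent Gaussians with the same means and covariances. If $|f|\le1$, the third derivatives of $x\mapsto\mathbb Ef(x+\eta\Gamma)$ in unit directions are at most $C\eta^{-3}$. The third absolute moment of each replacing Gaussian is at most a constant times that of the variable it replaces. By Taylor's theorem, the total variation error, averaged over $\Pi$, is at most
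$$CJ(\epsilon/\eta)^3\,\mathbb E\|X_1\|_F^3=O(1/n).$$

*Conclusion.* After the replacement, $F_b$ is $M_b$ plus an independent Gaussian. Given $\Pi$, this Gaussian has covariance $n^{10}\Sigma+\eta^2I$, and its law does not depend on $b$. The covariance preserves $V^\perp$ and is at least $n^8$ there.

So replacing $M_b$ by its orthogonal projection onto $V$ changes the law by at most $n^{-4}\mathbb E\|M_b\|_F\le n^{-3/2}$. The laws of the two projections are within $0.01$, because $\dim V\le k$. ∎

## 6. Proofs of the main theorems

We convert information about $d_A$ into moments using an analytic cutoff. Let
$$\chi(x)=\exp\big(-(1+x)^{1/3}\big),\qquad\mu_A=\sum_{i\le n}\chi\big(\sigma_i(A)^2\big)\,\delta_{\sigma_i(A)^2}.$$
For $x\ge0$ and $j\ge1$, elementary calculus gives
$$\chi(x)\le1,\qquad\chi(x)\ge\tfrac1{10}\ \text{ if }x\le4,\qquad x^j\chi(x)\le(3j)^{3j}\min(1,x)^j.\tag{7}$$

**Lemma 13.** Let $(A,B)$ be $t$-masked, and let $A^\flat$ be the part of $A$ with singular values at most $2$. Then
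$$N(A)\le4N(B)+N(A^\flat),\qquad N(A)\le3n^{3/2}N(B),$$
and $|\mu_A[j]-\mu_B[j]|\le(Cj)^{3j}$ for all $j\ge1$.

*Proof.* If $\sigma_i(A)>2$ then $\sigma_i(A)\le4\sigma_i(B)$, which gives the first claim. The second follows from $N(A)\le2N(B)+n$ and $1\le d_B(1)\le nN(B)^2$.

For the third, the function $f(z)=z^{j-1}\chi(z)$ is holomorphic off $(-\infty,-1]$, using the principal cube root. That root has argument at most $\pi/3$ in absolute value, so $|\chi(z)|\le\exp(-|1+z|^{1/3}/2)$. Cauchy's formula on a keyhole contour gives, for $x\ge0$,
$$f(x)=\int_1^\infty\frac{w(\lambda)}{x+\lambda}\,d\lambda,\qquad w(\lambda)=-\frac1\pi\operatorname{Im}f(-\lambda+i0).$$
Multiply by $x$ and sum over the squared singular values. This gives $\mu_A[j]=\int_1^\infty w(\lambda)d_A(\lambda)\,d\lambda$, and likewise for $B$. Therefore
$$|\mu_A[j]-\mu_B[j]|\le\int_1^\infty\lambda^{j-1}e^{-(\lambda-1)^{1/3}/2}\,d\lambda\le(Cj)^{3j}.\qquad∎$$

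**Proof of Theorem 1(b).** Approximation factors are at least $1$, so it suffices to treat a $t$-masked pair with $N(A)\ge8N(B)$. For such a pair, $N(A^\flat)\ge N(A)/2$.

Take $\mu=100\mu_A$ and $\nu=100\mu_B$. By Lemma 13 and (7), they satisfy (5) for an absolute constant $C_1$. Take $y_i=\min(1,\sigma_i(B)^2)$ and $\gamma=N(B)$. Then $\sum_iy_i\ge d_B(1)\ge t$, and $\sqrt{y_i}\,\varphi(i)\le\gamma$ by (1).

Let $W$ come from Proposition 11, and put $M_0=M(\nu)+W$ and $M_1=M(\mu)+W$. Lemma 10(a), applied to each of the 100 copies, gives
$$\mathbb EN(M_0)\le CnN(B),\qquad\mathbb EN(M_1)\le CnN(A)\le 3Cn^{5/2}N(B).$$
By (7) and Lemma 10(b), $N(M_1)\ge cnN(A^\flat)$ with probability at least $0.99$. So the pair is $(k,cN(A)/N(B))$-hard. Apply Lemma 12 and take the supremum over masked pairs. ∎

**Proof of Theorem 3.** Let $\beta,y_i,S_l$ be as in the definition of $\Psi=\Psi_N(t)$. Put $z_m=\inf_{l\ge1}(S_l/m)^{1/l}$, so that $\Psi=\max_m\varphi(m)\sqrt{z_m}/\beta$.

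We first record some simple bounds. Since $1\le S_l\le n+1$, we have $0<z_m\le1$, and restricting the infimum to $l\le K$ increases it by a factor of at most $4$. Taking $m=n$ and using $y_i\ge\beta^2/\varphi(n)^2$ gives $\Psi\ge1$. Taking $l=1$ and using $t\le n\beta^2$ gives $\Psi\le2n$.

*Upper bound.* Let $(A,B)$ be $t$-masked. By (1),
$$\min(1,\sigma_i(B)^2)\le\min\big(1,N(B)^2/\varphi(i)^2\big).$$
The left sides sum to at least $t$. Hence $r=N(B)/\beta$ is at least $1$, and $\min(1,\sigma_i(B)^2)\le r^2y_i$. By (7) and Lemma 13,
$$m\,\sigma_m(A^\flat)^{2l}\le10\mu_A[l]\le(Cl)^{3l}r^{2l}S_l .$$
Minimizing over $l\le K$ gives $\sigma_m(A^\flat)\le CK^{3/2}r\sqrt{z_m}$. Now (1) and Lemma 13 give $N(A)\le CK^{5/2}\Psi N(B)$.

*Lower bound.* Let $m$ attain the maximum in $\Psi$. Put $x=z_m/(40K^3)$ and $\mu_0=10m\,\delta_x$. Then $\mu_0[l]\le10S_l/(40K^3)^l$. For each $1\le l\le K$, define a signed measure $\omega_l$ as follows.

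* If $S_l\le2$, then $\mu_0[l]\le1$. Put $\omega_l=0$.
* Otherwise, choose $i$ maximizing $iy_i^l$, so that $S_l\le2Kiy_i^l$. Put $\omega_l=\mu_0[l]\,\omega_{l,y_i}$. It is supported on $[0,y_i]$, and (2) gives $\|\omega_l\|\le20Ki/(20K)^l\le i$.

Since $\sqrt{y_i}\,\varphi(i)\le\beta$, Lemma 10(a) gives $\mathbb EN(M(\omega_l^\pm))\le Cn\beta$. Let
$$\mu=\mu_0+\sum_l\omega_l^-,\qquad\nu=\sum_l\omega_l^+ .$$
Their moments of orders $1,\dots,K$ differ by at most $1$. They are supported on $[0,1]$ and have total mass at most $(K+10)n$. So (5) holds.

Apply Proposition 11 with $\gamma=\beta$, and put $M_0=M(\nu)+W$ and $M_1=M(\mu)+W$. Then
$$\mathbb EN(M_0)\le CKn\beta,\qquad\mathbb EN(M_1)\le C(K+\Psi)n\beta .$$
By Lemma 10(b), with probability at least $0.99$,
$$N(M_1)\ge cn\sqrt x\,\varphi(m)\ge c'n\beta\Psi/K^{3/2}.$$
The pair is therefore $(k,c\Psi/K^{5/2})$-hard, and Lemma 12 applies. ∎

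## 7. Proof of Corollary 4

Write $u=n/t$. In this section, implied constants may depend on $p$. For the Schatten $p$-norm, put $q=p/2$ and $h=\beta^p\le n$. Then $\varphi(i)=i^{1/p}$ and $y_i=\min(1,(h/i)^{1/q})$.

**(i)** Since $q<1$, we have $\sum_iy_i\asymp\min(h,h^{1/q})$, so $h\asymp t$. Also $1+\lfloor h\rfloor\le S_l\le1+t$ for all $l$. Each term in the definition of $\Psi$ increases with $m$. Thus
$$\Psi\asymp\inf_{l\ge1}u^{1/p-1/(2l)}=u^{1/p-1/2}.$$

**(ii)** For $1\le l\le j$, we have $\sum_iy_i^l\asymp n(h/n)^{l/q}$. Hence $h\asymp nu^{-q}$ and $S_j\asymp1+nu^{-j}$. Since $j+1>q$, we also have $S_{j+1}\asymp1+h$.

By definition, $\Psi^p=h^{-1}\max_mmz_m^q$. For every $m$,
$$mz_m^q=(mz_m^j)^{1-\theta}(mz_m^{j+1})^\theta\le S_j^{1-\theta}S_{j+1}^\theta .$$
This bound is attained within a factor of $2$. To see this, let $z=S_{j+1}/S_j\le1$ and $m_*=S_j/z^j\ge1$. The sequence $(S_l)_{l\ge0}$ is log-convex, so $S_l\ge m_*z^l$ for all integers $l\ge0$. In particular, $m_*\le S_0=n+1$. The integer $m=\min(n,\lfloor m_*\rfloor)$ therefore has $m\ge m_*/2$ and $z_m\ge z$. Consequently
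$$\Psi^p\asymp\frac{(1+nu^{-j})^{1-\theta}(1+nu^{-q})^\theta}{nu^{-q}}\asymp\max\Big\{u^{\theta(1-\theta)},\ \frac{u^{\theta(j+1)}}{n^\theta},\ \frac{u^q}{n}\Big\}.$$

**(iii)** Here $\varphi(i)=\min(i,\sqrt n)$. Summing gives $\beta^2\asymp t$ and $S_l\asymp\beta+n(\beta^2/n)^l$, uniformly in $l$. For every $l$, the term in the definition of $\Psi$ is largest at $m=\sqrt n$. Hence
$$\Psi\asymp\inf_{l\ge1}\max\big\{u^{1/2-1/(4l)},\ n^{1/(4l)}\big\}.$$
When $\Psi$ is within polylogarithmic factors of $n^\delta$, the relevant $l$ is the least one with $1/(4l)<\delta$. In that range $\Psi\asymp u^{(2l-1)/(4l)}$.

In each case, $\Psi$ is comparable in the relevant range to a maximum of terms that are strictly negative powers of $t$. Let $t_*\in[1,n]$ be the least $t$ at which this maximum is at most $D$. Changing $t_*$ by a polylogarithmic factor absorbs the logarithmic losses in approximation in Theorems 1(a) and 3. If the adjusted value exceeds $n$, store the whole matrix. If $t_*$ is polylogarithmic, the lower bound is trivial. So the optimal size is $\tilde\Theta(t_*^2)$, and solving for $t_*$ gives the stated expressions. ∎
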